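# Kosterlitz–Thouless scaling for inverse-square percolation, Ising and Potts chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random-cluster model on $\mathbb Z$ with couplings $\beta/n^2$ at large distance. For Bernoulli percolation we prove the universal jump relation $\beta_c\theta_c^2=1$, previously known only for the Ising model. We then determine the singularities on both sides of the transition: the order parameter has a cusp with exponent $2/(q+2)$, and the logarithm of the susceptibility diverges with the same exponent. The product of the two amplitudes is universal. These results hold for $q=1,2$ with arbitrary short-range couplings, and for every real $q\ge1$ when the nearest-neighbour coupling is large. The susceptibility law is new even for the Ising model.

## 1. Introduction

Fix $q\ge1$ and $J_n\ge0$ with $n^2J_n\to1$. Add a ghost vertex $g$ to $\mathbb Z$. Give the edge $xy$ the coupling $\mathsf J_{xy}=\beta J_{|x-y|}$, and the edge $xg$ the coupling $h\ge0$. The random-cluster model gives a set $\omega$ of open edges the weight
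$$q^{\#\text{clusters}}\prod_{e\in\omega}(e^{\mathsf J_e}-1).$$
In the wired infinite-volume limit, let $m(\beta,h)$ be the probability that $0$ is joined to $g$ or to infinity. Put $\theta(\beta)=m(\beta,0)=m(\beta,0+)$, $\beta_c=\inf\{\beta:\theta(\beta)>0\}$ and $\theta_c=\theta(\beta_c)$. Let $\chi(\beta)$ be the expected size of the cluster of $0$ at $h=0$.

The case $q=1$ is Bernoulli percolation, and integer $q\ge2$ gives the Potts model. For $q=2$, $m$ and $\chi$ are the magnetization and susceptibility of the Ising chain with couplings $\beta J_n/2$ and field $h/2$. Our $\beta$ is the $2\beta B$ of [B1].

### Previous results

The transition exists [FS, NS, ACCN] and satisfies $\beta_c\theta_c^2\ge1$. This inequality is due to Aizenman and Newman [AN] for $q=1$ and to [ACCN] for $q\ge1$; see also [DGT, WLCY]. Imbrie and Newman [IN] asked whether equality holds. The non-rigorous renormalization groups of Anderson–Yuval–Hamann [AYH], Kosterlitz [K] and, for Potts models, Cardy [C] predict equality and singularities of Kosterlitz–Thouless type.

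The best rigorous results are Bhattacharya's, and concern $q=2$. In [B1] he proves $\beta_c\theta_c^2=1$. In [B2], for exact inverse-square tails, he proves inverse-logarithmic laws for the critical isotherm and the critical correlations, and a square-root cusp for $\theta$. Below $\beta_c$ he obtains only lower bounds on $\chi$, and notes that the matching upper bound is missing.

### New results

**Theorem 1.** If $q\in\{1,2\}$ and $n^2J_n\to1$, then $\beta_c\theta_c^2=1$.

**Theorem 2.** Suppose that $J_n=n^{-2}$ for all large $n$, and that either

- (I) $q\in\{1,2\}$, or
- (II) $q\ge1$ is arbitrary and $J_1$ exceeds a constant depending on $q$ and $(J_n)_{n\ge2}$.

Put $\nu=2/(q+2)$. Then $\beta_c\theta_c^2=1$, and there is $A\in(0,\infty)$ such that
$$\beta_c\,m(\beta_c,h)^2=1+\frac{q}{2\log(1/h)}+O\!\left(\frac{\log\log(1/h)}{\log^2(1/h)}\right)\qquad(h\downarrow0),\tag{a}$$
$$\beta\,\theta(\beta)^2-1\sim A(\beta-\beta_c)^{\nu}\qquad(\beta\downarrow\beta_c),\tag{b}$$
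$$\log\chi(\beta)\sim\frac{\pi}{A\sin(\pi\nu)}\,(\beta_c-\beta)^{-\nu}\qquad(\beta\uparrow\beta_c).\tag{c}$$

The product of the amplitudes in (b) and (c) is therefore $\pi$ for the Ising model and $2\pi/\sqrt3$ for percolation.

To our knowledge, all these statements are new for $q\ne2$. For $q=2$, statement (c) is new, while Theorem 1, (b) and the leading term of (a) are due to [B1, B2]. Some assumption on the tail is necessary in Theorem 2, since slowly converging tails change the exponents [B2]. We do not treat small $J_1$ when $q\notin\{1,2\}$.

### Inputs and method

Besides standard correlation inequalities and the Lee–Yang theorem, we use the following.

- **(E1)** [AN, ACCN] $\beta_c<\infty$ and $\beta_c\theta_c^2\ge1$.
- **(E2)** [IN, Theorem 1.2] $\beta_c\to1$ as $J_1\to\infty$ with the other couplings fixed.
- **(E3)** [IN, Proposition 2.3] If $\beta\theta(\beta)^2=1$, an interval of length $L$ is disjoint from all infinite clusters with probability $L^{-o(1)}$.
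- **(E4)** [H, Section 3] Let $P_\beta(n)$ be the probability that the cluster of $0$ has at least $n$ sites, and let $\sigma_\beta(n)=n^{-1}\sum_{j\le n}P_\beta(j)$. For $\beta$ in a compact subset of $(0,\infty)$, the lower right $\beta$-derivative of $\log P_\beta(n)$ is at least $c/\sigma_\beta(n)-C$.

Section 3 constructs an analytic renormalization map for every real $q\ge1$. It is a polymer renormalization in the tradition of [BY, F], but it acts on set partitions rather than on fields. Section 4 shows that the critical model enters its domain, and Sections 5–6 analyse the orbits. The plan of approximating a truncated chain and then iterating an analytic map is also that of [B2] for $q=2$.

Section 7 proves the upper bound on $\chi$. There we *increase* the long-range couplings scale by scale, which keeps the flow perturbative while the magnetization decreases to zero.

## 2. Two inequalities

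Write $m_{\mathsf J}(h)$ for the magnetization with general summable couplings $\mathsf J=(\mathsf J_n)$. For finite-range couplings the infinite-volume measure is unique, and it is the limit of the measures on cycles.

**Lemma 1.** Let $0\le\mathsf J'\le\mathsf J$ and $\ell=\sum_{n\ge1}(\mathsf J_n-\mathsf J'_n)$. Then
$$m_{\mathsf J'}(h)\le m_{\mathsf J}(h)\le m_{\mathsf J'}(h+2\ell).\tag1$$
If $\mathsf J$ has finite range and $\phi$ is its zero-field measure, then
$$\sum_{n\ge1}(\mathsf J_n-\mathsf J_n')\,\phi(0\leftrightarrow n)\ge\ell\,m_{\mathsf J'}(h)^2-h.\tag2$$

*Proof.* Work on a finite graph, allow connections through $g$, and let $G_x=\{x\leftrightarrow g\}$. The derivative of $\mathbb P(G_0)$ in $\mathsf J_{xy}$ is
$$(1-1/q)\operatorname{Cov}(1_{G_0},1_{x\leftrightarrow y})+q^{-1}\,\mathbb P(G_0\text{ fails, but holds once }xy\text{ is opened}).$$
The last probability is at most the sum of its analogues for the edges $xg$ and $yg$. Also
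$$1_{x\leftrightarrow y}=1_{G_x}+1_{G_y}-1_{G_x\cup G_y}+1_{x\leftrightarrow y\not\leftrightarrow g}.$$
The third term on the right, with its sign, has nonpositive covariance with $1_{G_0}$ by FKG. So does the fourth, by conditioning on the cluster of $x$. Hence the derivative in $\mathsf J_{xy}$ is at most the sum of the derivatives in $\mathsf J_{xg}$ and $\mathsf J_{yg}$. Interpolation and monotonicity give (1).

For (2) we follow the deletion argument of [B1]. Let $q>1$. On a cycle, let $p(\mathsf J,h)$ be the pressure, computed with an extra factor $e^{-\mathsf J_e/q}$ per edge and divided by $1-1/q$. Its derivatives in $\mathsf J_n$ and $h$ are $\mathbb P(0\leftrightarrow n)$ and $\mathbb P(G_0)$. By monotonicity and FKG, the left side of (2) is at least
$$p(\mathsf J,0)-p(\mathsf J',0)\ge p(\mathsf J,h)-p(\mathsf J',h)-h\ge\ell\,m_{\mathsf J'}(h)^2-h.$$
The case $q=1$ follows by continuity on the finite cycle. ∎

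Fix a smooth nonincreasing $\psi$ with $\psi=1$ on $[0,1/32]$ and $\psi=0$ on $[1/16,\infty)$. Put $\mathsf J_n^L=\beta J_n\psi(n/L)$ and $m^L=m_{\mathsf J^L}$. For large $L$, (1) gives
$$m^L(h)\le m(\beta,h)\le m^L(h+70\beta/L).\tag3$$

## 3. The renormalization map

Fix $a_0\ge1$. The parameter $a$ below is a complex number near $a_0$. It plays the role of $\sqrt\beta$ times the density of the locally dominant cluster.

### 3.1 Diagrams and activities

A *diagram* is a set partition of two terminals $l,r$ and marks $1,\dots,k$. It records which of these points lie in the same cluster. We take complex linear combinations of diagrams, with the $\ell^1$ norm $|\cdot|$. A diagram is declared zero if one of its marks is a singleton.

For two points $s,t$, the operator $\mathsf j_{st}$ fixes a diagram in which they lie in the same class. Otherwise it merges their classes and multiplies by $1/q$. These operators are commuting projections, and $e^{\lambda\mathsf j_{st}}=1+(e^\lambda-1)\mathsf j_{st}$ adds an edge of coupling $\lambda$.

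Let $\mathsf b_{st}$ be $\mathsf j_{st}-1/q$, followed by erasing those of $s,t$ that are marks. It gives zero if an erased mark was a singleton, so it respects our convention.

The *product* of two diagrams identifies the $r$ of the first with the $l$ of the second, and erases this point. The *closure* of a diagram applies $q\,\mathsf j_{lr}$ and erases both terminals. The diagrams without marks are $1=[lr]$ and $\Pi=[l|r]$. Put
$$\mathsf k=q\Pi-1,\qquad\mathsf o=1-\mathsf j_{lr}.$$
For integer $q$, the *kink* $\mathsf k$ is a change of Potts colour. The *even* and *odd* parts of $F$ are $F_e=\mathsf j_{lr}F$ and $F_o=\mathsf oF$. The kink is odd.

An *activity* of integer length $n$ is a sequence $F=(F\langle k\rangle)_{k\ge0}$, where $F\langle k\rangle$ is a permutation-covariant measure on $[0,n)^k$ with values in combinations of $k$-mark diagrams. Activities are multiplied by placing them side by side. The *pure* activity $P_a$ has length one and
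$$P_a\langle k\rangle=a^k\,dx_1\cdots dx_k\;[l\,1\cdots k\,r].$$
A *sharp kink* is $\mathsf k$ with a pure stretch on each side.

**Energies.** For an even kernel $\Gamma$, define
$$(\Delta_\Gamma F)\langle k\rangle=\tfrac12\iint\Gamma(x-y)\,\mathsf b_{xy}\,F\langle k+2\rangle(\,\cdot\,,dx,dy).$$
Define $U_\Gamma F$ by the same integral over $\mathbb R^2$, with $F$ extended by copies of $P_a$ on both sides, and with the scalar $a^2(1-1/q)\,dx\,dy$ subtracted from each pair. Thus a point to the left of $F$ acts as $a\,dx$ times the terminal $l$, and similarly on the right. Two exterior points contribute zero if they lie on the same side, and $-a^2\mathsf o\,dx\,dy$ otherwise.

Let $\Gamma_R(x)=[\psi(|x|/R)-\psi(|x|)]/x^2$. Since $\int_0^\infty t\,\Gamma_R(t)\,dt=\log R$, the limit
$$U=\lim_{R\to\infty}\bigl(U_{\Gamma_R}+a^2(\log R)\,\mathsf o\bigr)$$
exists. These operators commute with each other and with padding by $P_a$. The operator $U$ annihilates $P_a$ and sharp kinks.

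Fix a large integer $M$. Let $\mathsf S$ divide lengths by $M$ and multiply by $1/M$ for each mark. Since $\Gamma_R-\Gamma_M=M^{-2}\Gamma_{R/M}(\cdot/M)$,
$$\mathsf S\,e^{U_{\Gamma_M}}=M^{-a^2\mathsf o}\,e^{-U}\,\mathsf S\,e^{U}.\tag4$$

**Norms.** A *block* $B$ is a unit interval with integer endpoints. Nonnegative random variables $G,(\zeta_B)$ *majorize* $F$ if
$$|F\langle k\rangle(I_1\times\dots\times I_k)|\le\mathbb E\Bigl[G\prod_i\zeta_{B_i}\Bigr]$$
for all $k$ and all intervals $I_i$ contained in blocks $B_i$. Let $Z_B$ be independent, with density proportional to $e^{-\gamma z^2}$ on $(0,\infty)$. Let $\|F\|$ be the least constant $G$ such that $G,(Z_B)$ majorize $F$. This norm is submultiplicative, and we complete with respect to it. We use three rules.

- **(M1)** The operators $e^{\pm U}$, $e^{\Delta_{\Gamma_M}}$ and, on lengths at least $M$, $e^{U_{\Gamma_M}}$ multiply $G$ by at most $\exp(C_0\sum_B(1+\zeta_B^2))$. Here $C_0$ does not depend on $M$ or $\gamma$. Indeed, on $B\times B'$ the kernel is a mixture of indicators of rectangles, of total mass $O((1+\operatorname{dist}(B,B'))^{-2})$.
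- **(M2)** The operator $\mathsf S$ replaces the $\zeta_B$ by their averages over groups of $M$ blocks.
- **(M3)** $\|F\|\le\mathbb E[G\prod_BCe^{2\gamma\zeta_B^2}]$. This holds because $\mathbb EZ^k\ge z^k\,\mathbb P(Z\ge z)\ge cz^ke^{-2\gamma z^2}$.

Take $\gamma=4C_0$.

### 3.2 Representations

Let $\mathsf J$ have finite range, let $L$ be an integer, and let $b>0$. Consider the zero-field model on $\mathbb Z/NL\mathbb Z$. Distribute each mark according to atoms of mass $\sqrt b/L$ at the points $i/L$. Sum the diagram induced by $\omega$ against the weight of $\omega$. This gives an activity $\mathcal Z_N$ on $\mathbb R/N\mathbb Z$ with no terminals.

For a sequence $W=(W_n)_{n\ge1}$ of activities of lengths $n$, put $\|W\|=\sum_nH^n\|W_n\|$, where $H$ is a large constant. Define $\operatorname{Tr}_NW$ by summing over all tilings of $\mathbb R/N\mathbb Z$ by arcs with integer endpoints: put $W_n$ on each arc of length $n$, multiply, and close.

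We say that $W$ *represents $\mathsf J$ at $(L,b)$* if, for some $\Lambda\ne0$,
$$\|\Lambda^{-N}\mathcal Z_N-\operatorname{Tr}_NW\|=O(H^{-N})\qquad(N\to\infty).\tag5$$

For $q=2$ we require (5) only modulo activities of Ising value zero. The *Ising value* of a closed diagram is the mean of the product of the spins at its marks, when its classes receive independent fair signs. Activities of Ising value zero keep that property under $\Delta_\Gamma$ and $\mathsf S$, and they do not affect the magnetization.

For $K=(K_n)$, write
$$(e^UK_n)\langle0\rangle=\alpha_n+\alpha_n''\,\mathsf k,\qquad(e^UK_n)_e\langle1\rangle([0,n))=\alpha_n'\,[l1r].$$
Put $y_a(K)=\sum\alpha_n''$. Taking $a=a_0$ in $U$, put
$$e_0(K)=\sum\alpha_n,\qquad e_1(K)=\sum(\alpha_n'-a_0n\alpha_n).$$
These functionals are bounded for large $H$. A pair $(a,K)$ stands for $W=P_a+K$. It is *normalized* if $e_0(K)=e_1(K)=0$.

Replacing $W_n$ by $\lambda^{-n}W_n$ only rescales $\operatorname{Tr}_NW$. If $W$ is close to $P_{a_0}$ in the norm with $2H$ in place of $H$, there is a unique $(\lambda,a)$ near $(1,a_0)$ for which $(\lambda^{-n}W_n)_n-P_a$ is normalized. This follows from the implicit function theorem, since the Jacobian at $P_{a_0}$ is triangular with diagonal $(-1,-1)$. This normalization is holomorphic and independent of $M$.

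### 3.3 One step

The parameter $\rho$ below changes the strength of the remaining tail. It equals $1$ unless stated otherwise.

**Proposition 2.** For $H$ large, and then $M$ large, there is a holomorphic map $\mathcal R_\rho(a,K)=(a',K')$ on normalized pairs. It is defined near $(\rho,a,K)=(1,a_0,0)$, preserves reality, and has the following properties.

1. If $(a,K)$ represents $\mathsf J$ at $(L,b)$, then $(a',K')$ represents $\mathsf J_n+bn^{-2}[\psi(n/(ML))-\psi(n/L)]$ at $(ML,\rho^2b)$.
2. For linear maps $\mathcal L_e,\mathcal L_o$ depending on $(\rho,a)$,
$$a'=\rho a+O(\|K_e\|+\|K\|^2),$$
$$K_e'=\mathcal L_eK_e+O(\|K\|^2),\qquad K_o'=\mathcal L_oK_o+O(\|K\|\,\|K_o\|).$$
3. At $\rho=1$ we have $y_a\circ\mathcal L_o=M^{1-a^2}y_a$. If also $a=a_0$, then with constants independent of $M$,
$$\|\mathcal L_e\|=O(1/M),\qquad\mathcal L_oK=M^{1-a^2}y_a(K)\,\bar{\mathsf k}+O(\|K\|/M).$$
Here $\bar{\mathsf k}$ is the average of the sharp kinks of length $3$ located at $j/M$, $0\le j<M$.

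*Proof.* Up to a factor $\mathrm{const}^N$, the new $\mathcal Z_N$ is $\mathsf Se^{\Delta_{\Gamma_M}}\mathcal Z_{MN}$, with an extra factor $\rho$ per mark.

*Regrouping.* Expand $\operatorname{Tr}_{MN}(P_a+K)$, and call the $K$-tiles *polymers*. Group the old blocks into new blocks of $M$. A polymer of length $n$ starting in new block $i$ *claims* the new blocks $i,\dots,i+\lceil n/M\rceil+1$. Merge claims that share a block. The merged claims and the unclaimed blocks are the new tiles. Call a configuration *exceptional* if every boundary between new blocks is interior to some claim.

In a nonexceptional configuration, every new tile ends with a block free of polymers. The range of $\Gamma_M$ is at most $M/16$. Hence $\Delta_{\Gamma_M}$ acts as a constant times $N$, plus the sum of the operators $U_{\Gamma_M}$ of the new tiles. The nonexceptional terms therefore sum to $\mathrm{const}^N\operatorname{Tr}_N(P_{\rho a}+\tilde K)$. Here $\tilde K_{n'}$ is the sum, over all configurations whose claims merge into $n'$ blocks, of their images under $\mathsf Se^{U_{\Gamma_M}}$, with a factor $\rho$ per mark. Define $(a',K')$ by normalizing $P_{\rho a}+\tilde K$.

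*Convergence.* Polymers of lengths $n_1,\dots,n_p$ form a tile of at most $\bar n=\sum(n_i/M+3)$ new blocks, in at most $2^{M\bar n}$ ways. By (M1)–(M3), these terms have total norm at most $C_1^{M\bar n}\prod\|K_{n_i}\|$, where $C_1$ is independent of $H$ and of large $M$. Thus the $p$-polymer part of $\tilde K$ has $2H$-norm at most
$$\Bigl(\sum_n(2HC_1^M)^{n/M+3}\|K_n\|\Bigr)^p.$$
Take $H\ge\max(4,C_1^{16})$ and $M\ge32$. For $n>M$ the coefficient of $\|K_n\|$ is then at most $H^{n/2}$. So the displayed quantity is at most $(C_M\|K\|)^p$, and polymers longer than $M$ contribute at most $H^{-M/2}\|K\|$ to the linear part. This proves holomorphy.

Exceptional configurations have $\bar n\ge N$, so the same estimate bounds their sum by $O((2H)^{-N})$. The old error in (5) becomes $O((C/H)^{MN})$. This proves 1.

The linear part of $\tilde K$ preserves even and odd parts, and $K_o=0$ implies $\tilde K_o=0$. The normalizing parameters depend only on the even part. This proves 2.

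*The linear part.* Let $\rho=1$. By (4), polymers of length $n\le M$ contribute
$$M^{-a^2\mathsf o}e^{-U}\sum_{n\le M}\sum_{j=0}^{M-1}\mathsf S\bigl(P_a^j\,(e^UK_n)\,P_a^{3M-j-n}\bigr).\tag6$$
Longer polymers give the same expression with more padding. Applying $y_a$ proves the exact identity in 3.

Now let $a=a_0$. Long polymers are negligible in $e_0,e_1,y_a$ as well, up to $O(H^{-M/2}\|K\|)$. Evaluate the double sum in (6) on $I_1\times\dots\times I_k$. Each mark contributes its pure value $a|I_i|$ plus a correction from the interval occupied by the polymer. The correction is majorized by $\Xi/M$, where $\Xi=\sum_B(Z_B+a)$ runs over the polymer's blocks. Put $\zeta=a+\Xi/M$ and expand in the corrections.

- In the odd part, order zero gives $My_a(K)\bar{\mathsf k}$. The other orders, summed over $j$, are majorized by $Ck\,\Xi\,\zeta^k$.
- In the even part, order zero is proportional to $e_0(K)=0$. At order one, the polymer lies entirely inside or entirely outside $I_i$ for all but $O(n)$ values of $j$. So the corrections sum over $j$ to $(\alpha_n'-an\alpha_n)|I_i\cap[0,1)|+O(n\Xi/M)$. The main terms cancel because $e_1(K)=0$. The higher orders are majorized by $k^2\Xi^2\zeta^k/M$.

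Each bound is to be multiplied by $\|K_n\|\exp(C_0\sum_B(1+Z_B^2))$. Use $k^2\le C2^k$, then apply (M1) to $e^{-U}$, and finally (M3). Since $\zeta^2\le C+CM^{-1}\sum_BZ_B^2$, the resulting expectations are at most $C^n\|K_n\|$ in the odd part and $C^n\|K_n\|/M$ in the even part. Sum over $n$ with $H$ large. As $a_0\ge1$, this proves 3. ∎

### 3.4 Reading off the magnetization

Fix $u_0=200a_0/\theta_c$ in case (I) and in Theorem 1, and $u_0=200$ in case (II). Take $H$ large in terms of $u_0$.

**Lemma 3.** Suppose that $(a,K)$ is close to $(a_0,0)$ and represents $\mathsf J$ at $(L,b)$. For $u\in[1/u_0,u_0]$,
$$\sqrt b\;m_{\mathsf J}(u\sqrt b/L)=a+O(\|K_e\|+\|K\|^2).$$
The left side is a fixed holomorphic function of $(u,a,K)$.

*Proof.* The field is introduced by adding a terminal $g$ and applying $\exp(u\int\mathsf b_{xg})$, where the integral is over one extra mark. By (M1)'s argument, this costs at most a constant factor per block in the zero-mark and one-mark parts. The desired quantity is the limit, as $N\to\infty$, of a ratio: the coefficient of $[1g]$ in the one-mark part per block, divided by the zero-mark part.

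Give each tile its own ghost, and identify the ghosts in a product by applying $q\,\mathsf j$. The partitions of $\{l,r,g\}$ then span a finite-dimensional algebra. Its idempotent $\mathsf g=q^{-1}[lrg]$ satisfies $\mathsf gF\mathsf g\in\mathbb C\mathsf g$ for every $F$.

Let $\hat W(z)$ and $\hat W^\bullet(z)$ be the zero-mark and integrated one-mark parts of $\sum z^nW_n$ in the field. For $\operatorname{Tr}_NW$, the denominator and numerator are obtained from the coefficients of $z^N$ in the closures of
$$z\hat W'(z)(1-\hat W(z))^{-1}\qquad\text{and}\qquad\hat W^\bullet(z)(1-\hat W(z))^{-1}.$$
At $K=0$ we have $\hat W=ze^{ua(\mathsf g-1/q)}$. Take the Schur complement with respect to $\mathsf g$, which is a scalar function. It shows that for small $K$ the inverse has exactly one pole in $|z|\le e^{ua_0(1/q-1/2)}$. This pole is simple and lies near $e^{-ua(1-1/q)}$.

The ratio therefore converges, locally uniformly, to a ratio of residues. This limit is holomorphic and equals $a$ at $K=0$. The error in (5) is negligible for large $H$. Finally, the term of $\operatorname{Tr}_N(P_a+K)$ linear in $K_o$ vanishes, because closing applies $\mathsf j_{lr}$. ∎

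Suppose that $J_n=n^{-2}$ for $n\ge L_0/32$, and that some pair represents $\mathsf J^{L_0}$ at $(L_0,\beta)$. Its $k$-th iterate $(a_k,K_k)$ represents $\mathsf J^{L_k}$, where $L_k=L_0M^k$. By (3) and Lemma 3, as long as the orbit stays in the domain,
$$\beta\,m(\beta,1/L_k)^2=a_k^2+O(\|K_{k,e}\|+\|K_k\|^2).\tag7$$

### 3.5 Cardy's equations

Now let $a_0=1$. By Proposition 2, at $\rho=1$ the map $\mathcal L_o$ has an isolated simple eigenvalue $M^{1-a^2}$. Its eigenvector $\kappa_a$, normalized by $y_a(\kappa_a)=1$, is holomorphic in $a$, and $\kappa_1=\bar{\mathsf k}+O(1/M)$. Put
$$x=a^2-1,\qquad y=y_a(K),\qquad v=K_o-y\kappa_a,\qquad w=(K_e/y^2,\;v/y).$$
Identify $\ker y_a$ with $\ker y_1$ by projection along $\kappa_1$. Near $(1,0)$, at $\rho=1$,
$$\begin{gathered}\|K_e'\|\le\tfrac13\|K_e\|+C\|K_o\|^2,\qquad\|v'\|\le\tfrac13\|v\|+C\|K\|\,\|K_o\|,\\ y'=M^{-x}y+O(\|K\|\,\|K_o\|).\end{gathered}\tag8$$

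By part 2 of Proposition 2, the map in the coordinates $(x,y,w)$ extends holomorphically across $y=0$. This holds for $w$ in any bounded set, once $x$, $y$ and $\rho-1$ are small. It has the form
$$1+x'=\rho^2(1+x)+y^2f_1,\qquad y'=y\bigl(M^{-x}+yf_2+O(\rho-1)\bigr),\tag9$$
with $f_1,f_2$ holomorphic.

At $x=y=0$ and $\rho=1$, the map on $w=(w_e,w_o)$ is triangular: $w_o'=\mathcal L_ow_o$, and $w_e'$ is $\mathcal L_ew_e$ plus a quadratic polynomial in $w_o$. It therefore has a fixed point $w_*$ that attracts bounded sets geometrically. Choose an equivalent norm in which the map is $\frac12$-Lipschitz in $w$ near $(0,0,w_*)$. Let $f_1^*,f_2^*$ be the values of $f_1,f_2$ there, and put $\vartheta=\log M$.

**Lemma 4.** For some $c_*>0$, we have $f_1^*=-2qc_*^2\vartheta$ and $f_2^*=(q-2)c_*\vartheta$.

*Proof.* Start from $W=(1+t\,\mathsf k)P_1$ and $\mathcal Z_N=\operatorname{Tr}_NW$. Then $x=0$, $y=t$, and $w$ does not depend on $t$. The first $t$-derivative of $w_k$ at $t=0$ is bounded in $k$. So (9) gives the Taylor expansions
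$$y_k=t+(f_2^*k+O(1))t^2+\cdots,$$
$$x_k=(f_1^*k+O(1))t^2+(f_1^*f_2^*k^2+O(k))t^3+\cdots.$$
The proofs of Proposition 2 and Lemma 3 apply uniformly for small complex $t$. Hence the magnetization after $k$ steps, in the field $h=M^{-k}$, has the expansion of $1+x_k/2$, with the same error terms.

We now compute this magnetization directly. For integer $q$, the model is a Potts chain of unit cells, with weight $t$ per colour change and interaction $\Gamma_{M^k}$. Put
$$\varphi_k(d)=\int_0^\infty\min(s,d)\,\Gamma_{M^k}(s)\,ds.$$
In a background of the ghost's colour, a droplet of length $d$ costs $2\varphi_k(d)$. Two adjacent droplets of different colours cost $\varphi_k(d)+\varphi_k(d')+\varphi_k(d+d')$. The magnetization is $1-\frac q{q-1}\mathbb P(\text{cell }0\text{ does not have the ghost's colour})$. It therefore equals
$$1-qt^2\sum_{d\ge1}d\,e^{-2\varphi_k(d)-hd}-q(q-2)t^3\sum_{d,d'\ge1}(d+d')\,e^{-\varphi_k(d)-\varphi_k(d')-\varphi_k(d+d')-h(d+d')}+\cdots.$$
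On a finite cycle, the numerator and denominator are Laurent polynomials in $q$, up to a common factor. So this expansion holds for every $q\ge1$.

We have $\varphi_k(d)=\varphi_\infty(d)-\varphi_\infty(hd)$. Here $\varphi_\infty(d)=\log(d/c_*)$ for $d\ge1$ and some $c_*>0$, and $0\le\varphi_\infty(s)\le C\log(1+s)$. The two sums are therefore $c_*^2k\vartheta+O(1)$ and $c_*^3(k\vartheta)^2+O(k)$. Compare coefficients and let $k\to\infty$. ∎

Put $X=\vartheta x$, $Y=\vartheta c_*y$ and $z=(X,Y,w-w_*)$. At $\rho=1$ we obtain the equations predicted in [C]:
$$\begin{aligned}X'&=X-2qY^2+O(|Y|^2|z|),\\ Y'&=Y\bigl(1-X+(q-2)Y+O(|X|^2+|Y||z|)\bigr).\end{aligned}\tag{10}$$
In the variables $S=X+2Y$ and $T=X-qY$, for which $Y=\nu(S-T)/2$, they read
$$S'=S-2YS+O_3,\qquad T'=T+qYT+O_3.\tag{11}$$
Here $O_3$ denotes holomorphic functions that are $O(|Y|(|X|+|Y|)|z|)$.

## 4. Entering the domain

**Proposition 5.** Let $\varepsilon>0$.

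(I) Let $q\in\{1,2\}$, $n^2J_n\to1$ and $a_0=\sqrt{\beta_c}\,\theta_c$. There is $\varepsilon'>0$ such that the following holds for every large multiple $L$ of $16$. For $|b-\beta_c|<\varepsilon'$, and for $\beta$ in an $L$-dependent neighbourhood of $\beta_c$, the coupling $\mathsf J^L$ is represented at $(L,b)$ by a real normalized pair within $\varepsilon$ of $(a_0,0)$. The pair is analytic in $(\beta,b)$.

(II) Let $q\ge1$ and $a_0=1$. For $L$ large, and then $J_1$ large, the same holds with $b=\beta$ near $\beta_c$. Moreover $0<\|K_o\|\le Cy$, with $C$ independent of $\varepsilon$.

### 4.1 Proof of (II)

Let $p$ be the pure one-site activity, whose marks sit on a single atom of mass $\sqrt\beta$. The nearest-neighbour chain is represented exactly by $(1+qt\,\Pi)p$, where $t=(e^{\beta J_1}-1)^{-1}$.

Apply the regrouping of Proposition 2 once, with $L$ in place of $M$, with $p$ in place of $P_a$, and with the couplings $\mathsf J_n^L$, $n\ge2$. Each tile is a finite sum, so for fixed $L$ the series converges when $t$ is small. The result is $P_{\sqrt\beta}+O(1/L)+O_L(t)$.

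Its odd part is $c_Lt$ times a sum of $L$ lattice kinks, plus $O_L(t^2)$, where $c_L>0$. Each lattice kink is within $O(1/L)$ of a sharp kink, and a sharp kink has $y=1$. Normalize and use (E2). ∎

### 4.2 Three lemmas

For the rest of this section, $q\in\{1,2\}$, $\beta=\beta_c$ and $\theta=\theta_c$. The first lemma is the plateau argument of [B1].

**Lemma 6.** For every $t>0$, $m^L(t/L)\to\theta$ as $L\to\infty$.

*Proof.* For $t\ge70\beta_c$ this follows from (3). The functions $m^L(t/L)$ are holomorphic with positive real part on $\operatorname{Re}t>0$. For $q=2$ this is the Lee–Yang theorem. For $q=1$ it follows from $m^L(h)=1-\mathbb Ee^{-h|\mathcal C|}$, where $\mathcal C$ is the cluster of $0$. The functions form a normal family, and the identity theorem finishes the proof. ∎

For a profile $s$ on an interval $I\subset[0,1]$, put
$$\mathcal E_R(s)=\iint_{I\times I}\frac{\psi(|x-y|)-\psi(R|x-y|)}{|x-y|^2}\,\bigl(\theta^2-s(x)s(y)\bigr)\,dx\,dy.$$

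**Lemma 7.** Given $\eta,\Lambda>0$, there is $R$ such that $\mathcal E_R(s)>\Lambda$ whenever $|s|\le\theta$ and $|\int_Is|\le\theta|I|-\eta$. The bound persists for signed measures of total variation at most $2$ in a weak neighbourhood of this set.

*Proof.* The set is weakly compact, and $\mathcal E_R$ is weakly continuous. On the set, $\mathcal E_R$ increases with $R$. By Dini's argument it suffices to show that $\mathcal E_R(s)\to\infty$ for each $s$ in the set.

Suppose not. Since $\theta^2-s(x)s(y)\ge\theta|s(x)-s(y)|$, the function $t^{-2}\|s(\cdot+t)-s\|_{L^1(I\cap(I-t))}$ is integrable at $0$. So the difference quotients of $s$ tend to zero along a sequence, and $s$ is constant, as in [Br]. The constant must be $\pm\theta$, which is excluded. ∎

The next lemma says that sparse clusters cannot travel. Its proof is a weighted second-moment argument in the spirit of [Sh] and [AN].

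**Lemma 8.** Consider independent percolation on $\mathbb Z\cap(-\infty,D]$ with edge probabilities $1-e^{-\lambda_{xy}}$, where
$$\lambda_{xy}\le C_*|x-y|^{-2}1_{|x-y|\le r},\qquad D\ge3r.$$
Let $\mathcal C$ be the union of the clusters of a fixed set $\mathcal A\subset(-\infty,0]$. There are $\eta_0,C>0$, depending only on $C_*$, such that for $\eta\le\eta_0$,
$$\mathbb P\bigl(\mathcal C\text{ meets }(D-r,D],\ |\mathcal C\cap(0,D]|\le\eta D\bigr)\le C\sqrt\eta\;r/D.$$

*Proof.* For $r<i\le D-r$, let $\mathcal F_i$ be generated by the edges inside $(-\infty,i]$. Let $\mathcal C_i$ be the set joined to $\mathcal A$ by these edges. Define

- $G_i$, the event that $|\mathcal C_i\cap(i-n,i]|\le\sqrt\eta\,n$ for all $1\le n\le r$;
- $N_i$, the event that no open edge joins $\mathcal C_i$ to $(i,D]$;
- $\Lambda(i,j)=\sum_{x\in\mathcal C_i,\,y>j}\lambda_{xy}$ for $j\ge i$.

The variable $\xi_i=1_{G_i}(1_{N_i}e^{\Lambda(i,i)}-1)$ satisfies $\mathbb E[\xi_i\mid\mathcal F_i]=0$. For $i\le j$, let $N_{ij}$ be the event that no open edge joins $\mathcal C_i$ to $(i,j]$. Condition first on $\mathcal F_j$, using $\mathcal C_i\subset\mathcal C_j$, and then on $\mathcal F_i$. This gives
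$$\mathbb E\,\xi_i\xi_j=\mathbb E\bigl[1_{G_i\cap G_j\cap N_{ij}}\,e^{\Lambda(i,i)}(1-e^{-\Lambda(i,j)})\bigr]\le\mathbb E\bigl[1_{G_i}(e^{\Lambda(i,j)}-1)\bigr].$$
We have $\Lambda(i,i+d)=0$ for $d\ge r$. For $d<r$, summation by parts on $G_i$ gives $\Lambda(i,i+d)\le C\sqrt\eta\,\log(2r/(d+1))$. Hence
$$\mathbb E\Bigl(\sum_i\xi_i\Bigr)^2\le C\sqrt\eta\,rD.$$
On the event in the lemma, no $N_i$ occurs. By the maximal inequality, $G_i$ fails for at most $2\sqrt\eta\,D$ indices. So $\sum\xi_i\le-D/4$ on that event, and Chebyshev's inequality concludes. ∎

### 4.3 Reduction of (I)

Put $r=L/16$ and cut the chain into blocks of $L$ sites. We will write the weight of a block, including its marks, as a matrix $V(\xi,\xi')$ indexed by data at its two ends. We will split it as
$$V(\xi,\xi')=\mathsf L(\xi)\,P_{a_0}\,\mathsf R(\xi')+E(\xi,\xi').$$
Expanding around the cycle gives $\operatorname{Tr}_NW$ plus the closure of $E^N$, where $W_n=\mathsf RE^{n-1}\mathsf L\,P_{a_0}$. So it suffices to show, for each $\delta>0$ and all large $L$,
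$$|\mathsf R\mathsf L-1|\le C\delta,\qquad\|W_n\|\le C(C\delta)^{n-1},\qquad\|\text{closure of }E^N\|\le C_L(C\delta)^N.\tag{12}$$

We do this at $\beta=b=\beta_c$. Afterwards we keep $\mathsf L$ and $\mathsf R$ fixed. A small change of $b$, and an $L$-dependent small change of $\beta$, alter each entry of $V$ by at most $\delta$ times its total weight. The estimates below absorb this. Analyticity follows because $V$ is a finite sum.

### 4.4 Percolation

Couple the configurations $\omega^{L/R}\subset\omega^L\subset\omega$, with couplings $\mathsf J^{L/R}$, $\mathsf J^L$ and $\beta_cJ$, by independent sprinkling. Call a site *big* if its $\omega$-cluster has at least $\sqrt L$ sites. By the ergodic theorem, the big sites are asymptotically equidistributed on scale $L$, with density $\theta$. Let $I$ be an interval of $L/2$ or $L$ sites.

**Claim 1.** With probability tending to one, some cluster of $\omega^L|_I$, called the *giant*, contains all but $o(L)$ big sites of $I$.

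*Proof.* Fix a small $\epsilon>0$, and obtain $I'$ by removing $\epsilon L$ sites at each end of $I$. By Lemma 6, for fixed $R$ the probability that a given site has an $\omega^{L/R}$-cluster of more than $L$ sites tends to $\theta$. So for all but $o(L)$ big sites of $I$, this cluster leaves $I$.

Apply Lemma 8 to the right and to the left of a site of $I'$, with $D=\epsilon L$. The probability that its $\omega^{L/R}$-cluster leaves $I$, while its cluster inside $I$ has fewer than $\eta_0\epsilon L$ sites, is $O(1/(\epsilon R))$. Hence at most $1/(\eta_0\epsilon)$ clusters of $\omega^{L/R}|_I$, all made of big sites, cover the big sites of $I'$. The fraction they miss tends to zero in probability as $L\to\infty$ and then $R\to\infty$.

Split these clusters into two groups, each with at least $\epsilon L/2$ sites in $I'$. Their density profiles $s_1,s_2$ satisfy $s_1+s_2\approx\theta$ weakly. When $s_1+s_2=\theta$ and $s=s_1-s_2$,
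$$\theta^2-s(x)s(y)=2s_1(x)s_2(y)+2s_2(x)s_1(y).$$
Apply Lemma 7 with a fixed cutoff, and then take $R$ larger. It shows that the total sprinkling rate between the two groups tends to infinity with $R$. There are at most $2^{1/(\eta_0\epsilon)}$ splits, so with high probability each is crossed by a sprinkled edge. One cluster then contains all but $\epsilon L$ of the covered sites. Let $\epsilon\to0$. ∎

**Claim 2.** With probability tending to one, no other cluster of $\omega^L|_I$ joins the first $r$ sites of $I$ to its last $r$ sites.

*Proof.* The expected number of open edges leaving the first $r$ sites is $O(\log L)$. So, by Claim 1, the non-giant clusters that meet these sites contain only $o(L)$ other sites. Condition on the cluster of a uniformly chosen site of $I$. When the giant exists, this cluster is the giant with probability at least $\theta/2$. Its complement carries independent percolation, to which Lemma 8 applies with $\eta\to0$. ∎

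Let $\xi$ be the set of open edges between two consecutive blocks. These sets are independent. Regard their endpoints as extra terminals, called *legs*. Let $V(\xi,\xi')$ be the probability of $\xi'$, times the mean partition induced on legs and marks by the edges inside the block.

Let $\mathsf L(\xi)$ be the law of the partition induced by the edges of the left half-block on the left legs and one further terminal, which stands for the largest cluster of that half. Define $\mathsf R(\xi')$ similarly from the right half, multiplied by the probability of $\xi'$.

Apply Claim 1 to the block and to both halves, and Claim 2 to both halves. With high probability the two half-giants are joined, and the partition of the legs is obtained by gluing the two independent half-block partitions along them. A mark lies in the giant with asymptotically uniform density $a_0$. Otherwise it is a singleton, up to mass $o(1)$, because there are $O(\log L)$ legs on average. The factor $\mathbb EZ^k$ in the norm makes these estimates uniform in the number $k$ of marks.

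Thus $\|E(\xi,\xi')\|/\mathbb P(\xi')$ is bounded by a constant and has mean $o(1)$. Every second factor in a product of such ratios is independent, which gives the last two bounds in (12). The first bound says that the giants of adjacent half-blocks are joined. This is Claim 1 for their union. ∎

### 4.5 The Ising model

We work with spins. By the Griffiths inequalities, every zero-field free or plus state with couplings at most the critical ones satisfies
$$\bigl\langle e^{\sum h_x\sigma_x}\bigr\rangle\le\exp\Bigl(m(\beta_c,2h)\sum|h_x|\Bigr)\qquad(|h_x|\le h).\tag{13}$$
This is the pressure ceiling of [B1].

**Step 1: the profile is constant.** Consider the model $\mathsf J^L$ on $\mathbb Z$, and a subsequential weak limit in law $s$ of its spin profile on scale $L$. By (13), $|s|\le\theta$. Apply (2) with $\mathsf J'=\mathsf J^{L/2}$ and $h=t/L$, use Lemma 6, and let $t\to0$. It follows that $s(x)s(y)=\theta^2$ for almost all pairs whose distance lies in some open interval. Hence $s\equiv\theta$ or $s\equiv-\theta$ on all of $\mathbb R$.

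**Step 2: bad blocks are rare.** Fix $\eta$ with $\sqrt\eta\ll\delta$. Call a block *$\pm$good* if $|\sum_{x\in I}\sigma_x\mp\theta|I||\le\eta L$ for all subintervals $I$, and *bad* if it is neither. We claim that for large $L$ and every finite set $\mathcal X$ of blocks,
$$\mathbb P(\text{all blocks of }\mathcal X\text{ are bad})\le\delta^{|\mathcal X|}.\tag{14}$$
Put
$$\mathcal H_B=\tfrac12\sum_{x<y\in B}(\mathsf J^L_{y-x}-\mathsf J^{L/R}_{y-x})(\theta^2-\sigma_x\sigma_y).$$
Let $\langle\cdot\rangle'$ be the state in which these interactions are removed for $B\in\mathcal X$. By Jensen's inequality, the Griffiths inequalities, and Step 1 for $\mathsf J^{L/R}$,
$$\bigl\langle e^{\sum\mathcal H_B}\bigr\rangle=1\big/\bigl\langle e^{-\sum\mathcal H_B}\bigr\rangle'\le e^{\sum\langle\mathcal H_B\rangle'}\le e^{o(1)|\mathcal X|}.$$
Given $\Lambda$, Lemma 7 provides $R$, $\eta'>0$ and a finite subdivision of the block with the following property. Every bad block either has $\mathcal H_B\ge\Lambda$, or has a cell whose mean spin exceeds $\theta+\eta'$ in absolute value. For any set of blocks, the first alternative costs $e^{-\Lambda+o(1)}$ per block. By (13), the second costs $Ce^{-cL}$ per block. One alternative holds on at least half of $\mathcal X$. Taking $\Lambda$ large proves (14).

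**Step 3: a good block forgets its boundary data.** The last $r$ spins $\xi$ of successive blocks form a Markov chain. Let $\mathsf T$ be its kernel and $\mu$ its stationary law. Write $\mathsf T=\mathsf T_++\mathsf T_-+\mathsf T_0$, according to whether the traversed block is $+$good, $-$good or bad. Put $\mathsf D=\mathsf T_0+\delta\mathsf T$. By (14),
$$\mu\mathsf D^n1\le(2\delta)^n.\tag{15}$$

We use disagreement percolation, in the spirit of [vdB]. Let $I$ be the first $15r$ sites of a block. Take independent configurations $\sigma,\sigma'$ on $I$, with arbitrary boundary data $(\xi,\xi')$ and $(\zeta,\zeta')$. Put $\bar\sigma=(\sigma+\sigma')/2$ and $d=(\sigma-\sigma')/2$. Given the spins, open each edge $xy$ that meets $I$ and has $d_xd_y=1$ independently, with probability $1-e^{-2\mathsf J^L_{xy}}$. Reversing $d$ on an open cluster preserves the unnormalized joint weight.

Consider the event that $\sum_I\bar\sigma\ge\theta|I|-\eta L$ and that at least $2\eta L$ sites of $I$ are joined to the boundary. Set $d=+1$ on all clusters of disagreement sites that meet the boundary. This is a weight-preserving injection into a system with other boundary data. The interior clusters have symmetric signs, so at least half the weight of the image has $\sum_I\sigma\ge\theta|I|+\eta L$. Boundary data change weights by a factor at most $L^C$. So by (13) the event has probability at most $L^Ce^{-cL}$.

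Combine this with Lemma 8, applied conditionally on the spins. Uniformly in the boundary data, the probability that both blocks are $+$good and an open path joins the two boundaries is at most $C\sqrt\eta+o(1)\le\delta$.

Let $\Sigma$ be $\mathsf T(\xi,\xi')\mathsf T(\zeta,\zeta')$ times the probability that no such path exists and that the block sum of $\bar\sigma$ exceeds $\theta L/2$. Reversing $d$ on the clusters that meet the right boundary shows that $\Sigma$ is symmetric in $\xi'$ and $\zeta'$. If neither block is bad, the condition on $\bar\sigma$ says that both are $+$good. Therefore
$$|\mathsf T_+(\xi,\xi')\mathsf T_+(\zeta,\zeta')-\Sigma|\le\mathsf D(\xi,\xi')\mathsf T(\zeta,\zeta')+\mathsf T(\xi,\xi')\mathsf D(\zeta,\zeta').$$
Combine this with the same inequality for $\xi',\zeta'$ exchanged. Multiply by $\mu(\zeta)$ and sum over $\zeta,\zeta'$. With $p=\mu\mathsf T_+1\to\frac12$ and $\mathsf Q=1\otimes\mu$, we obtain, entrywise,
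$$|p\,\mathsf T_\pm-(\mathsf T_\pm1)\otimes(\mu\mathsf T_\pm)|\le3\mathsf D+\mathsf{DQ}+\mathsf{QD}.\tag{16}$$
The case of the minus sign follows by symmetry.

**Step 4: conclusion.** Let $V$ be $\mathsf T$ with the spin inserted at each mark. Take $\mathsf L_\pm=\mathsf T_\pm1$ and $\mathsf R_\pm=\mu\mathsf T_\pm/p$. Read $P_{a_0}$ as the diagonal matrix of the two constant profiles $\pm a_0$. A good profile is within $C\eta$ of a constant one in our norm. So (16) gives, entrywise,
$$\|E\|\le C(\mathsf D+\mathsf{DQ}+\mathsf{QD}).$$
Expanding products and using (15) proves the last two bounds in (12). The first follows from Step 1.

The resulting $W_n$ are flip-symmetric $2\times2$ matrices. Convert them to diagrams by
$$W_n^{++}\,[l\,1\cdots k\,r]+W_n^{+-}\bigl(2[l\,1\cdots k\,|\,r]-[l\,1\cdots k\,r]\bigr).$$
Matrix traces of products then equal the Ising values of the corresponding closures. This proves Proposition 5. ∎

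## 5. The critical orbit

By Proposition 2, at a real point $(a_*,0)$ with $a_*>1$, both $\mathcal L_e$ and $\mathcal L_o$ have spectral radius less than one. Such a point is therefore *stable*: every nearby real orbit converges to some $(a_\infty,0)$ with $a_\infty>1$.

**Proof of Theorem 1.** By (E1), it suffices to exclude $a_0=\sqrt{\beta_c}\,\theta_c>1$. In Proposition 5(I), choose $b<\beta_c$, then $L$, and then $\beta<\beta_c$, so that $\beta J_n\ge b/n^2$ for $n\ge L/32$. The orbit converges to some $(a_\infty,0)$ with $a_\infty>1$. All the couplings it represents are at most $\beta J$. Lemma 3 gives $\theta(\beta)\ge b^{-1/2}$, which contradicts $\beta<\beta_c$. ∎

From now on, assume the hypotheses of Theorem 2, so that $a_0=1$. Fix a small $\delta$. Start the orbit at $\beta=b=\beta_c$ within $\delta^2$ of $(1,0)$, in such a way that
$$0\le\beta_c\,m(\beta_c,1/L_k)^2-1\le\delta^2\qquad\text{for all }k\ge0.$$
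This is possible by Theorem 1 in case (I), and by (E1) and (E2) in case (II).

**The orbit stays in the domain.** Up to the first time that $|y|>\delta$, (7) and (8) give $\|K_e\|,\|v\|,|x|\le C\delta^2$ and $|y'|\le(1+C\delta)|y|+C\delta^3$. If that time were finite, it would be preceded by $\lfloor1/\delta\rfloor$ steps with $|y|\ge c\delta$. During these steps $w$ is bounded independently of $\delta$, so after a bounded number of them it is close to $w_*$. By (10), $x$ then decreases by at least $c\delta^2$ per step, hence by $c\delta$ in total. This contradicts $|x|\le C\delta^2$.

**The orbit converges.** By (8), the cone $\{\|v\|\le|y|,\ y\ne0\}$ is invariant. If the orbit never enters it, then $K_k\to0$ exponentially. Inside the cone, $y$ keeps its sign, $|y'|\ge0.9|y|$, and
$$\|K_e'\|/y'^2\le\tfrac12\|K_e\|/y^2+C.$$
So $w$ eventually stays near $w_*$. Then (10) forces $\sum y_k^2<\infty$. In both cases $K_k\to0$, and $a_k^2\to\beta_c\theta_c^2$ by (7).

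If this limit exceeded one, stability and continuity in $\beta$ would give $\theta(\beta)>0$ for some $\beta<\beta_c$. Hence $\beta_c\theta_c^2=1$ in case (II) as well.

**The orbit enters the cone.** In case (II) we start with $0<\|K_o\|\le Cy$. By (8), the orbit enters the cone after a bounded number of steps, with $y>0$.

In case (I), exponential convergence and (7) would give $m(\beta_c,h)-\theta_c=O(h^c)$. Let $\mathcal N_L$ be the event in (E3), which has probability $L^{-o(1)}$.

- For $q=1$, $\mathcal N_L$ is independent of the edges inside the interval. By Claim 1, the origin lies in a finite cluster of at least $\theta_cL/2$ sites with probability at least $c\,\mathbb P(\mathcal N_L)$.
- For $q=2$, the spin sum $\mathcal S$ of the interval has mean $\theta_cL$ in the plus state, and is symmetric given $\mathcal N_L$. Hence $\langle e^{\mathcal S/L-\theta_c}\rangle\ge1+c\,\mathbb P(\mathcal N_L)$, and we apply (13).

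In both cases $m(\beta_c,2/L)-\theta_c\ge L^{-o(1)}$, a contradiction.

**The sign of $y$.** For $q=2$, equations (10) are unchanged by $Y\mapsto-Y$, so we may assume $Y>0$.

For $q=1$, suppose $y<0$ and consider a late iterate. The zero-mark part of $\sum z^nW_n$ is diagonal in the idempotents $\Pi$ and $1-\Pi=-\mathsf k$. So the tilings of a long unmarked arc of length $n$ sum to
$$c_1\lambda_1^n\,\Pi+c_2\lambda_2^n\,(1-\Pi)+O(2^{-n}),$$
where $c_i=1+O(|y|)$ and $\lambda_1=1+O(y^2)$. Since $\kappa_1=\bar{\mathsf k}+O(1/M)$ and $v/y\to0$, we have $\lambda_2\ge1+|y|/2$.

Place two marks in antipodal blocks of a long cycle. The dominant term has the factor $1-\Pi$ on both arcs. The marks are joined unless both arcs are cut, so this term equals
$$\bigl(a^2(1-1-1+0)+O(|y|)\bigr)\lambda_2^N<0.$$
The total weight is asymptotic to $\lambda_1^N>0$. Thus a connection probability would be negative. Hence $y>0$.

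**Proof of (a).** For large $k$ we have $Y_k>0$, and $X_k$ decreases to $0$. So $X_k>0$, and the ratio $\varrho_k=T_k/S_k$ is bounded. Also $S_{k+1}/S_k\to1$, so contraction gives $|w_k-w_*|=O(S_k)$. Now (11) gives
$$S'/S=1-2Y(1+O(S)),\qquad\varrho'-\varrho=Y\bigl((q+2)\varrho+O(S)\bigr).$$
The first relation shows that $S_k$ decreases and that $\sum Y_k=\infty$. If $|\varrho_k|\ge CS_k$ at some large $k$, with $C$ large, the second relation makes $|\varrho|$ grow by a factor at least $1+Y$ at every later step. This contradicts boundedness.

Hence $T_k=O(S_k^2)$ and $1/S'-1/S=\nu+O(S)$. It follows that
$$S_k=\frac1{\nu k}+O\Bigl(\frac{\log k}{k^2}\Bigr),\qquad T_k=O(k^{-2}),\qquad X_k=\frac q{2k}+O\Bigl(\frac{\log k}{k^2}\Bigr).\tag{17}$$
Since $\log L_k=k\vartheta+O(1)$, (7) and monotonicity in $h$ prove (a). ∎

## 6. Near-critical orbits

Fix a large $k_0$. Consider a family of orbits of $\mathcal R_1$, indexed by $k\ge k_0$, that depends analytically on a real parameter $\epsilon$ and is the critical orbit at $\epsilon=0$. The main example is $\beta=\beta_c+\epsilon$.

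Let $\delta S_k,\delta T_k,\delta w_k$ be the differences from the critical orbit. Put $d_k=\max(|\delta S_k|,|\delta T_k|,c|\delta w_k|)$, with $c$ a small constant. By (11) and (17), as long as $d_k\le1/k$,
$$\delta T_{k+1}=\Bigl(1+\frac q{2k}\Bigr)\delta T_k+O(k^{-3/2}d_k+d_k^2),$$
$$\delta S_{k+1}=\Bigl(1-\frac2k\Bigr)\delta S_k+\frac{\delta T_k}k+O(k^{-3/2}d_k+d_k^2),$$
and $c|\delta w_{k+1}|\le d_k$.

Put $d=k_0^{-q/2}d_{k_0}$, and note that $1+q/2=1/\nu$. By induction, as long as $k^{1/\nu}d$ is below a small constant,
$$d_k\le Ck^{q/2}d,\qquad\left|\frac{\delta T_k}{k^{q/2}}-\frac{\delta T_j}{j^{q/2}}\right|\le Cd\,\bigl(j^{-1/2}+k^{1/\nu}d\bigr)\quad(k_0\le j\le k).\tag{18}$$
The constants do not depend on $k_0$. In particular, the limit
$$\lambda=\lim_{k\to\infty}k^{-q/2}\,\partial_\epsilon T_k\big|_{\epsilon=0}$$
exists.

Take $k=\lfloor t|\epsilon|^{-\nu}\rfloor$ with $t$ small, and let $\epsilon\to0$. Then (17) and (18) give
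$$\nu kS_k=1+O(t^{1/\nu})+o(1),\qquad T_kS_k^{q/2}=\nu^{-q/2}\epsilon\,\bigl(\lambda+O(t^{1/\nu})+o(1)\bigr).\tag{19}$$
While $S$ and $T$ are $O(|\epsilon|^\nu)$, so is $w-w_*$. After dividing $S,T$ by $|\epsilon|^\nu$, (11) is thus a convergent Euler scheme, with step $|\epsilon|^\nu$, for
$$\dot S=-2YS,\qquad\dot T=qYT.$$
This system conserves $TS^{q/2}$. Letting $t\to0$ in (19) identifies the limit as the solution with
$$S\sim\frac1{\nu t}\quad(t\to0),\qquad TS^{q/2}=\operatorname{sgn}(\epsilon)\,\nu^{-q/2}\lambda.$$
The convergence is locally uniform on the interval of existence of this solution.

If the conserved quantity is zero, then $X=q/(2t)$. If it equals $\pm\alpha^{1/\nu}$ with $\alpha>0$, then $s=\alpha/S$ satisfies
$$\dot s=\nu\alpha(1\mp s^{1/\nu}),\qquad s(0)=0.$$
For the plus sign, $X\to\alpha$ and $Y\to0$ as $t\to\infty$. For the minus sign, $S\to0$, $Y\to\infty$ and $X\to-\infty$ at the time
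$$t_*=\frac1{\nu\alpha}\int_0^\infty\frac{ds}{1+s^{1/\nu}}=\frac{\pi}{\alpha\sin(\pi\nu)}.\tag{20}$$

**The ordered endpoint.** Suppose that $\lambda>0$ and $\epsilon>0$. At a large rescaled time we have $0<Y\le\eta X$, with $\eta$ as small as we please. Let $\bar X$ be the value of $X$ at that time. As long as $X\ge\bar X/2$, (10) gives $Y'\le(1-\bar X/4)Y$. The total later decrease of $X$ is therefore $O(\eta^2\bar X)$. So the orbit converges, $K_k\to0$, and
$$\lim_kX_k\sim\alpha\,\epsilon^\nu.\tag{21}$$

**Positivity of $\lambda$.** Consider the family obtained from the critical orbit by using $\rho^2=1+\epsilon/\beta_c$ in the step that arrives at $k_0$. It corresponds to raising $\beta$ only in the tail beyond $L_{k_0}$. By (9),
$$\delta T_{k_0}=(\vartheta/\beta_c)\,\epsilon\,(1+O(1/k_0)),\qquad d_{k_0}=O(|\epsilon|).$$
By (18) with $j=k_0$, this family has $\lambda>0$ when $k_0$ is large. For $\epsilon>0$ its couplings are at most $\beta J$, where $\beta=\beta_c+\epsilon$. Lemma 3 and (21) then give $\beta\theta(\beta)^2-1\ge c\epsilon^\nu$.

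By (7), the limiting solution for the physical family $\beta=\beta_c+\epsilon$, $\epsilon>0$, satisfies $X\ge c$ throughout its interval of existence. This is impossible if its $\lambda$ is zero or negative. So the physical family has $\lambda>0$.

Let $\alpha$ be the corresponding constant, and put $A=\alpha/\vartheta$. Then (7) and (21) prove (b). ∎

## 7. The essential singularity

Let $\beta=\beta_c-\tau$. By (20), statement (c) is equivalent to $\log\chi(\beta)\sim\vartheta\,t_*\tau^{-\nu}$.

### Lower bound

Take $t<t_*$ and $k=\lfloor t\tau^{-\nu}\rfloor$, and put $L=L_k$. Lemma 3 gives $\beta\,m^L(1/L)^2\ge\frac12$. Apply (2) to $\mathsf J'=\mathsf J^L$, $\mathsf J=\mathsf J^{ML}$ and $h=1/L$. Here $\ell\ge10\beta/L$ and $\mathsf J_n-\mathsf J_n'\le C/L^2$. Hence $\chi(\beta)\ge cL$. Let $t\uparrow t_*$.

### Upper bound

**Step 1: reaching a fixed value of $Y$.** Fix a small $\delta$, independent of $\tau$. Given $\eta>0$, at some step before $t_*\tau^{-\nu}$ we have $Y\ge\tau^\nu/\eta$ and $|S|\le Y/2$. In the region $|S|\le Y/2$, $Y\le\delta$, equations (10) and (11) give
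$$Y'=Y+Y(qY-S)+O(\delta Y^2)\ge Y+Y^2/3,\qquad|S'|\le Y/2.$$
So within $4\eta\tau^{-\nu}$ further steps we reach a point with
$$Y=\delta+O(\delta^2),\qquad-3\delta\le X\le-3\delta/2,\qquad|w-w_*|=O(\delta).$$
Restart the step count at this point.

**Step 2: holding the orbit in place.** Left alone, the orbit would now leave the domain. Put $g_k=\log(Y_k/\delta)$, and choose $\rho_k$ at each step so that
$$X_{k+1}=(q-2)Y_k+\delta g_k.$$
As long as $|g_j|\le1$ for $j\le k$, this is possible by (9), with
$$\rho_k-1=O(|X_{k+1}-X_k|+\delta^2)=O(\delta).$$
Moreover $|w_k-w_*|=O(\delta)$, and
$$g_{k+1}=g_k-X_k+(q-2)Y_k+O(\delta^2+|\rho_k-1|).$$
In particular $g_{k+1}-g_k=O(\delta)$. For $k\ge1$ it follows that $X_{k+1}-X_k=O(\delta^2)$, hence $\rho_k-1=O(\delta^2)$. Therefore
$$g_{k+1}=(1-\delta)g_k+O(\delta^2)\qquad(k\ge1).$$
Thus $g_k=O(\delta)$ for all $k$, and the construction continues indefinitely.

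Let $b_k=\beta\prod_{j<k}\rho_j^2$ be the current strength of the tail. By (9) and Lemma 4,
$$1+x_{k+1}\le\rho_k^2\,(1+x_k)\,e^{-c\delta^2}.$$
For $k\ge1$ we have $X_k\ge-\delta-O(\delta^2)>X_0$. Consequently
$$b_k\ge\beta\,e^{c\delta^2k}.$$
So the couplings represented by this orbit dominate the true truncated couplings.

After $O(\log(1/\tau))$ steps we have $b_k\ge\tau^{-4}$. Let $L$ be the scale reached. Then
$$\log L\le\vartheta\,(t_*+4\eta)\,\tau^{-\nu}+O(\log(1/\tau)).\tag{22}$$
Lemma 3 with $u=1$, monotonicity in the couplings, and (3) give
$$m(\beta,1/L)\le m^L(\sqrt{b_k}/L)\le2/\sqrt{b_k}\le2\tau^2.$$

**Step 3: from small magnetization to bounded susceptibility.** In a field $h$, the non-ghost edges dominate the zero-field configuration. Each ghost edge is open with conditional probability at least $(1-e^{-h})/q$. Therefore $\sigma_\beta(L)\le C\,m(\beta,1/L)\le s$, where $s=C\tau^2$.

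Suppose that $\sigma_{\beta'}(n)\le s'$, with $s'$ small. By (E4), lowering $\beta'$ by $C_2s'$ makes $P(n)\le s'/4$. At the lowered value,
$$\sigma(4n)\le\sigma(n)/4+P(n)\le s'/2.$$
Iterating, at $\beta-2C_2s$ we have $\sigma(n)\le2s\sqrt{L/n}$ for all $n\ge L$. Lower the parameter by a further $s$ and apply (E4) again. This gives $P(n)\le C\exp(-c\sqrt{n/L})$ for $n\ge L$. Summing over $n$,
$$\chi(\beta_c-\tau-C\tau^2)\le CL.$$
Since $\tau+C\tau^2\sim\tau$ and $\eta$ is arbitrary, (22) gives the upper bound in (c). This completes the proof of Theorem 2. ∎
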